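# Universal finite generation in the homology of graph configuration spaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a finite graph $G$, let $F_n(G)$ be the space of $n$ distinct ordered points of $G$, and let $B_n(G)=F_n(G)/S_n$. Adding particles on edges makes $\mathcal H_q(G)=\bigoplus_nH_q(B_nG)$ a finitely generated graded module over $\mathbb Z[E(G)]$ [ADK]. Ramos [Ra] proved uniform finite generation along FI-graphs with linearly many edges. He asked whether it holds for all finitely generated FI-graphs, even for complete graphs.

The underlying problem is *universal finite generation*: do finitely many graphs account for the homology of the configuration spaces of all graphs? This is the main conjecture of Knudsen and Ramos [KR]. It was known:

- in degree one [KP, CL], and for two particles [HNT];
- in degree two for unordered configurations on planar graphs [AK];
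- for cographs [KR];
- with contractions in place of embeddings, for bounded first Betti number [PR].

A version for all graphs, with a uniform bound on torsion, was announced in [MPR]. It rested on the categorical graph minor conjecture, which Ai and Shi have since disproved [AS]. The conditional proof in [KR] assumes the same conjecture.

We prove universal finite generation for all graphs.

**Theorem A.** For every $n$ there is a finite set $\mathcal G_n$ of graphs with the following property. For every graph $G$ and every $\mathbb Z[S_n]$-module $M$, the homology $H_*(B_nG;M)$ is generated by classes from subspaces of $G$ homeomorphic to members of $\mathcal G_n$.

The case $M=\mathbb Z[S_n]$ is the Knudsen–Ramos conjecture for $H_*(F_nG)$, and $M=\mathbb Z$ is its unordered form. The proof gives no explicit bound on $\mathcal G_n$. The number of particles needed does have a sharp bound.

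**Theorem B.** Let $G$ have no isolated vertices. With coefficients in any commutative Noetherian ring, $\mathcal H_q(G)$ has Castelnuovo–Mumford regularity at most $2q$. In particular, it is generated by classes with at most $2q$ particles.

The disjoint union of $q$ tripods attains this bound.

**Corollary C.**

1. For each $q$, finitely many classes on finitely many graphs generate $\mathcal H_q(G)$ under embeddings and edge stabilization, for every $G$ without isolated vertices.
2. A positive integer depending only on $q$ annihilates the torsion of $H_q(B_nG)$ for all $n$ and $G$. A positive integer depending only on $n$ does the same for $H_*(F_nG)$.
3. Ramos's question has a positive answer. For every finitely generated FI-graph $G_\bullet$ with injective transition maps and no isolated vertices, $\mathcal H_q(G_\bullet)$ is finitely generated over $\mathbb Z[E(G_\bullet)]$.

An [An] recently found torsion of every order in the unordered case. The ordered homology has been conjectured to be torsion-free [HKW, Conjecture 1.7]. This is false.

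**Theorem D.** The group $H_3(F_5(K_{5,10});\mathbb Z)$ has a direct summand $\mathbb Z/3$.

**Plan.** We show that the homology of a large graph comes from its proper minors. Section 3 treats graphs with long chains of small separations. Sections 4–7 treat graphs with a large clique minor or a suitable flat grid. There we break a class into relative classes and close each one up with a mirror image. Section 8 combines the cases. Theorems B and D are proved independently in Sections 9 and 10.

Besides textbook graph theory, we use the flat wall theorem (Section 4) and the following results.

**(R1)** [RS, XXIII, 1.7] Graphs with a fixed number of distinct labelled roots are well-quasi-ordered by rooted minors.

**(R2)** [RS, XIII, 5.4] For all $p,d$ there is $\theta$ with the following property. Suppose a graph has a $K_\theta$-model and a set $X$ of $p$ vertices, and no set of fewer than $p$ vertices separates $X$ from a branch set that it avoids. Then there is a $K_{p+d}$-model with the vertices of $X$ in distinct branch sets.

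**(R3)** [KP] If $K$ is simple, 3-connected and nonplanar, then $H_1(F_2K)$ is free of rank $2b_1(K)$.

## 2. Signed morphisms

Fix $n\ge1$. Graphs are loopless and may have parallel edges. A *cell* is a vertex or an edge. Two cells, or two chains, are *apart* if the closures of their supports are disjoint.

Let $D_n(G)\subseteq C_*(G)^{\otimes n}$ be spanned by the tuples of pairwise apart cells. For sufficiently subdivided $G$, this is an equivariant chain model of $F_n(G)$ [Ab]. For $n=2$ it suffices that $G$ be simple. Write $\mathsf h(\mathcal D)=H_*(\mathcal D\otimes_{S_n}M)$. No constant below depends on $M$.

A *map* $\Gamma\to\Gamma'$ is a chain map $C_*\Gamma\to C_*\Gamma'$ sending vertices to vertices. A minor model, with a spanning tree and a base vertex in each branch set, gives a *minor map*: each edge goes to the corresponding path between base vertices. In rooted models, the roots are base vertices. Minor maps preserve apartness and are closed under composition.

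Call $G$ *reducible* if, for every $M$, the group $\mathsf h(D_nG)$ is generated by the images of minor maps from proper minors.

**Theorem 2.1.** There are finitely many irreducible graphs.

This implies Theorem A. Subdivide $G$ sufficiently. By induction, $\mathsf h(D_nG)$ is generated by images from irreducible minors. A minor map from a graph of bounded size is supported on a subdivision of a graph of bounded size.

**Definition.** Let $Z$ be a common set of roots of $\Gamma$ and $\Gamma'$. Write $\Gamma\rightsquigarrow\Gamma'$ if there are finitely many maps $\varphi$ fixing $Z$, and integers $\mu_\varphi$ with sum $1$, such that
$$\sum\mu_\varphi\,\varphi^{\otimes j}\quad\text{sends}\quad D_j(\Gamma-Z_0)\ \text{ into }\ D_j(\Gamma'-Z_0)$$
for all $j\le n$ and $Z_0\subseteq Z$.

This relation is transitive and holds for rooted minors. The individual maps may cause collisions, but these cancel in the sum.

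A *descent* in a binary word, possibly only partially specified, is an index $j$ with $x_j=1$ and $x_{j+1}=0$. The next lemma is a form of the Nullstellensatz designs for the induction principle [BP].

**Lemma 2.2.** For $r\ge1$ there is an integer combination $\mu$ of binary words of length $2^r$, all beginning with $1$ and ending with $0$, with total mass $1$, such that the following holds. If a pattern on at most $r$ positions has a descent, then the words extending it have total mass $0$.

*Proof.* For $r=1$ take the word $10$. Given $\mu$ for $r$, put
$$\mu'=\mu\,\mathbf 0+\mathbf 1\,\mu-\mu\,\mu,$$
using concatenation and constant words of length $2^r$. No word has a descent at the middle.

Consider a pattern on at most $r+1$ positions with a descent in the first half. The term $\mathbf 1\mu$ contributes nothing. If all positions are in the first half, the other two terms cancel. Otherwise both vanish by induction. The second half is symmetric. ∎

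From now on $L=2^{6n}$, and $\mu$ is this combination for $r=6n$. Let $K_N*A$ be $K_N$ completely joined to an edgeless set $A$.

**Lemma 2.3.** Suppose the roots of $\Gamma$ are an edgeless set $A$ and $p$ further vertices. Then $\Gamma\rightsquigarrow K_{p+L}*A$.

*Proof.* Map $\Gamma$ into a large $K_N*A$, injectively on vertices. Given non-roots $v_1,\dots,v_L$, let $\varphi_x$ be the simplicial map $v_j\mapsto v_{j+x_j}$ fixing the other vertices. It avoids $v_1$ and identifies two vertices only at a descent. Lemma 2.2 gives $K_N*A\rightsquigarrow K_{N-1}*A$. Repeat. ∎

An *increasing chain* in $G$ is a decomposition into edge-disjoint subgraphs $S_0,\dots,S_{L+1}$ satisfying the following conditions. Put $Z_j=V(S_0\cup\dots\cup S_j)\cap V(S_{j+1}\cup\dots\cup S_{L+1})$.

- The sets $Z_0,\dots,Z_L$ are labelled bijectively by one set. Each label names either one constant vertex or $L+1$ distinct vertices.
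- For $1\le j\le L$, the graph $S_j$ contains disjoint paths, called *rails*, joining equally labelled vertices of $Z_{j-1}$ and $Z_j$.
- For $1\le j<L$, there is a rooted minor map $\psi_j:S_j\to S_{j+1}$ taking $Z_{j-1},Z_j$ to $Z_j,Z_{j+1}$ and respecting labels.

**Lemma 2.4.** Obtain $G'$ by deleting $S_1$ except for its rails, and contracting these rails. Then $G\rightsquigarrow G'$, rooted at $V(S_0\cup S_{L+1})$. The maps fix $S_0\cup S_{L+1}$ and send the middle part $S_1\cup\dots\cup S_L$ into its image in $G'$.

*Proof.* For a word $x$ in $\mu$, put $x_0=x_{L+1}=0$. Assign each cell $c$ to the first $S_j$ containing it. Send it to $c$ if $x_j=0$, and to $\psi_j(c)$ if $x_j=1$. If $c$ is an edge and $x_{j-1}\ne x_j$, add a suitably oriented rail of $S_j$ at each end in $Z_{j-1}$, so as to obtain a chain map. Since $x_1=1$, contracting the rails of $S_1$ gives a map $\varphi_x:G\to G'$.

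The chain $\varphi_x(c)$ depends only on $x_{j-1},x_j$ and lies in $S_j\cup S_{j+1}$. It touches a constant vertex only if $c$ does.

Suppose $x$ has no descent in the window $[j-3,j+2]$, and let $c'\in S_{j'}$ be apart from $c$. If $|j-j'|\ge3$, the images are apart by the preceding paragraph. If $|j-j'|\le2$, then $x$ is nondecreasing on the relevant interval. On the segments from $j$ to $j'$, the map $\varphi_x$ is then a minor map, so the images are again apart.

For a tuple of at most $n$ cells, group the words by their restriction to the union of the windows. Lemma 2.2 removes every group with a descent. Taking $c'$ to be a root gives the condition on roots. ∎

## 3. Chains of small separations

A *$k$-piece* is a set $P$ of edges whose boundary $\partial P$ has at most $k$ vertices. Here $\partial P$ consists of the vertices incident both with $P$ and with its complement.

**Proposition 3.1.** For every $k$ and every function $g$, there is $\ell$ such that no irreducible graph has $k$-pieces $P_1\subsetneq\dots\subsetneq P_\ell$ with $|P_j|\le g(j)$.

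*Proof.* First suppose that $G$ has $n+1$ increasing chains, and that the middle part of each lies in $S_0\cup S_{L+1}$ for every other. We show that $G$ is reducible.

For chain $t$, compose Lemma 2.4 with the minor map $G'\to G$ based at $Z_0$. This gives an equivariant chain endomorphism $\Theta_t$ of $D_nG$ factoring through a proper minor. Let $W_t$ be the set of cells outside $S_0\cup S_{L+1}$ for this chain. Then $\Theta_t$ fixes the tuples avoiding $W_t$, and every other $\Theta_s$ preserves their span. The $W_t$ are disjoint, so every tuple avoids one of them. Hence $\prod_t(1-\Theta_t)=0$. Expanding this identity proves reducibility.

Now suppose the proposition fails. König's lemma gives an infinite chain $P_1\subsetneq P_2\subsetneq\cdots$, with specified boundaries, each initial part of which occurs in an irreducible graph. For a finite set $P$ of edges in the union, define $\partial P$ to be its boundary in these graphs. This is well defined for all sufficiently long initial parts.

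Let $k_0\le k$ be least such that every finite edge set lies in a finite $k_0$-piece. All finite supersets of some finite set have boundary of size at least $k_0$. Choose a strictly increasing sequence of such supersets with boundary of size exactly $k_0$. By Menger's theorem, consecutive boundaries are joined by $k_0$ disjoint rails in the segment between them. Pass to a subsequence so that each rail is either constant or meets the boundaries in distinct vertices.

By (R1), all but finitely many segments are rooted minors of infinitely many later segments. So any union of consecutive late segments is a rooted minor of a suitable union starting immediately after it: embed the segments in order and join them along rails. Regrouping gives $n+1$ successive increasing chains. These occur in an irreducible graph, a contradiction. ∎

## 4. Flat grids and mirrors

A *flat grid with apex set $A$* is a family of disjoint connected *blocks* $Y_u\subseteq V(G)\setminus A$, indexed by a square in $\mathbb Z^2$, such that:

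- $Y_u$ and $Y_v$ are adjacent when $|u-v|_1=1$;
- if $u$ is not on the border, every neighbour of $Y_u$ lies in $A$ or in a block $Y_v$ with $|u-v|_\infty\le1$.

We may pass to a subsquare, or *coarsen* by merging equal squares of blocks.

**(R4)** For every $t$ there is $a$ such that, for every $\ell$, each $K_t$-minor-free graph of sufficiently large treewidth has a flat grid of side $\ell$ with $|A|\le a$.

This is a weak form of the grid and flat wall theorems [RS, V and XIII; KTW], which give a large flat wall in $G-A$. A bridge attaching well inside a flat wall has all its attachments within boundedly many bricks, since otherwise disjoint paths would join opposite corners. Cut the wall into large square patches, add the interior of each such bridge to a patch containing an attachment, and discard the outer patches.

For a grid indexed by $[-\ell,\ell]^2$, *ring $\rho$* and *box $\rho$* are the unions of the blocks with $|u|_\infty=\rho$ and $|u|_\infty\le\rho$, respectively.

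Given a positive integer function $d(\cdot)$, call the grid *reflecting* if the following holds whenever $d=d(p)$ satisfies $(p+1)d\le\rho$ and $\rho+d<\ell$. For $1\le i\le p$, choose an edge from $Y_{(id,\rho)}$ to $Y_{(id,\rho+1)}$, and call its second end a *port*. Let $\Gamma$ consist of these edges and the graph induced on $A$ and box $\rho$, omitting edges within $A$. Let $R$ be induced on $A$ and the blocks in $[0,(p+1)d]\times[\rho+1,\rho+d]$. Then
$$\Gamma\rightsquigarrow R,\quad\text{rooted at $A$ and the ports.}$$

A *pocket* is a connected set of vertices in non-border blocks with at most two neighbours outside $A$. These neighbours are its *attachments*. A pocket contains no whole block, because a non-border block has four disjoint routes to the border. So every block meeting a pocket contains an attachment.

**Lemma 4.1.** For all $a,q$ there is a function $d$ such that, for every $\ell$, the following holds. If $G$ has a sufficiently large flat grid with $|A|\le a$ whose pockets have at most $q$ vertices, then $G$ has a reflecting grid of radius $\ell$.

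*Proof.* We use a standard homogenization. Suppose each block carries a subset of a fixed finite set of colours. After passing to a subsquare and coarsening, every block carries every colour still present. To see this, subdivide into squares and recurse into one that misses a colour, if there is one.

Apply this to adjacency with the vertices of $A$, and drop from $A$ those no longer adjacent to the grid. Now every block is adjacent to all of $A$.

Divide the grid into many large squares $\Pi$. In the graph induced on $\Pi$, contract each border block. The non-corner border vertices lie in one 3-connected torso $K_\Pi$ of the decomposition along separations of order at most two. Thus $K_\Pi$ is a simple 3-connected rooted minor. Each component outside $V(K_\Pi)$ has at most two neighbours, and if it has two, they are adjacent in $K_\Pi$.

*Case 1: every $K_\Pi$ is nonplanar.* We first show that $K=K_\Pi$ can simulate a crossing.

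The map $H_1(D_2K)\to H_1(K\times K)$ is onto, since cycles that miss a vertex generate $H_1(K)$. By (R3) it is an isomorphism. Given distinct vertices $s,t,s',t'$, choose an $s$–$t$ path $\alpha_0$ avoiding $s',t'$, and an $s'$–$t'$ path $\beta_0$ avoiding $s,t$. The cycle $\partial(\alpha_0\otimes\beta_0)$ lies in $D_2K$, so it bounds there. Hence there are cycles $c_i,c_i'$ of $K$ with
$$T=\alpha_0\otimes\beta_0+\sum_i c_i\otimes c_i'\in D_2K.$$
Now use
$$c\otimes c'=(\alpha_0+c)\otimes(\beta_0+c')-(\alpha_0+c)\otimes\beta_0-\alpha_0\otimes(\beta_0+c')+\alpha_0\otimes\beta_0.$$
This writes $T$ as a signed average, of total mass $1$, of tensors $\alpha\otimes\beta$ with $\partial\alpha=t-s$ and $\partial\beta=t'-s'$. The averages of $\alpha$ and $\beta$ are $\alpha_0$ and $\beta_0$.

Draw $K_{p+L}$ in a rectangle with its $p$ roots on one side. Subdivide so that each edge is crossed at most once and crossing edges are apart. Coarsen the grid to the squares $\Pi$. For large $d(p)$, route this drawing through $R$. At each crossing, use a copy of $K_\Pi$ whose terminals are the middles of its four sides.

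Send each crossing pair of edges through the signed family $(\alpha,\beta)$, independently at different crossings. A tuple in $D_j$ uses each edge at most once, so the properties above cancel all collisions. Every block is adjacent to $A$. We obtain $K_{p+L}*A\rightsquigarrow R$, and Lemma 2.3 finishes this case.

*Case 2: some $K_\Pi$ is planar.* Away from the border of $\Pi$, the components outside $V(K_\Pi)$ are pockets. In this case we consider only these pockets. Move each into the block of one of its attachments. This preserves connectedness and adjacency of blocks. Restrict to the interior of $\Pi$. Contracting the pockets now makes the graph induced on the blocks planar.

The *type* of a pocket is the isomorphism class, fixing $A$, of the simple graph formed by its incident edges. There are boundedly many types. Homogenize again, for types and for adjacency with $A$. Then coarsen by a factor of nine.

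In each new block, the central old block contains a pocket of every type. If such a pocket has two attachments, they can be joined to the left and right columns of the new block, in some order, by disjoint paths avoiding the pocket. To see this, contract those two columns. By 3-connectivity of $K_\Pi$, two disjoint paths from the attachments cross the second and third old rings. Two disjoint half-rows join these rings to the two columns. A single vertex misses one path, one ring and one half-row, so Menger's theorem applies.

Define an *array* as follows. Take a rectangular grid and join its vertices to $A$. Replace each horizontal edge by the same string, containing one pocket of each type in series. Pockets with one attachment hang from the string.

After its pockets are contracted, $\Gamma-A$ can be drawn in a disc with the ports in order on the boundary. Indeed, ring $\rho+1$ contracts to a cycle through the ports, and the connected box lies on one side of it. Regard the pockets as edges or pendant edges, and approximate the drawing in a fine grid. This shows that $\Gamma$, with parallel edges identified, is a rooted minor of some array with the ports in its first row.

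Consecutive rows of an array form increasing chains, with $A$ as constant vertices. So do consecutive columns. By Lemma 2.4 we may reduce to at most $L+1$ rows, and at most $L+1$ columns between consecutive ports and beyond the extreme ports.

For $d$ large in terms of $n,a,q$, the reduced array is a rooted minor of $R$. Use a separate block for each pocket, and route its string through that block in whichever direction is required. ∎

## 5. Cores

We treat two situations together.

- **Clique case.** Here $A=\varnothing$. A *core* of order $\theta$ is a $K_\theta$-model. Its *members* are its branch sets. Its *inside* consists of all other vertices of $G$.
- **Flat case.** Fix a reflecting grid. A *core* of order $\theta$ is the graph induced on $A$ and non-border rings $\rho+1,\dots,\rho+\theta$, where $\rho\ge\theta$. Its *members* are these rings. Its *inside* is box $\rho$.

Write $\operatorname{In}(C)$ for the inside of a core $C$. Constants may depend on $n$ and, in the flat case, on the function $d$. Both kinds of core have the following properties.

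**(C1)** No set of fewer than $\theta$ vertices separates, in $C-A$, two members that it avoids.

**(C2)** Suppose a connected subgraph of $G-A$ meets $\operatorname{In}(C)$ and at most $b<\theta$ members. Then we can discard $b$ members to obtain a core whose inside contains this subgraph and $\operatorname{In}(C)$.

In the flat case, (C1) follows by using disjoint columns, and (C2) holds because the rings separate.

Let $C\subseteq H\subseteq G$. Let $\Delta\supseteq A$ be a vertex set with fewer than $\theta/3$ vertices in members. Define $r_\Delta(X)$ to be the least size of a set $\Sigma$ such that some component of $H-\Delta-\Sigma$ contains a whole member and misses $X$. Truncate this function at $\lfloor\theta/3\rfloor$.

This is a matroid rank function, as for tangles [RS, X]. Indeed, two witnessing components contain a common member by (C1). Submodularity then follows by applying submodularity of vertex boundaries to their union and intersection. We say that $X$ is *independent in $H-\Delta$* if $r_\Delta(X)=|X|$.

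**Lemma 5.1.** For all $p$ and $\theta'\ge3p$, the following holds for large $\theta$. Let $C\subseteq H$ have order $\theta$. Let $X\subseteq\operatorname{In}(C)$ be independent in $H-A$, with $|X|\le p$. Then there are a set $\Omega\subseteq V(H)\setminus A$, a core $C'\subseteq H-\Omega$ of order $\theta'$, a subgraph $R\subseteq H[\Omega\cup A]$, and disjoint paths $Q_x\subseteq H-A$ starting at the vertices $x\in X$. Each $Q_x$ has a marked *port* in $\Omega$, and:

1. Only the last vertex of $Q_x$ is outside $\Omega$. These last vertices are independent in $H-\Omega-A$ with respect to $C'$.
2. $\operatorname{In}(C')$ contains $\Omega$, the paths $Q_x$, and $\operatorname{In}(C)\setminus V(H)$.
3. Some vertex of $\Omega$ lies neither in $R$ nor on a path $Q_x$.
4. Let $\Gamma\subseteq G$ consist of the segments of the $Q_x$ up to their ports, together with a graph whose vertices lie in $A\cup X\cup(\operatorname{In}(C)\setminus V(H))$. Assume it contains $A$ but no edge within $A$. Then $\Gamma$ shares with $R$ only the vertices of $A$ and the ports, and $\Gamma\rightsquigarrow R$ with these roots.

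*Proof.* We may assume $|X|=p$.

In the clique case, (R2) gives $p$ branch sets rooted at $X$ and $L+1+p+\theta'$ others. The rooted sets and $L$ others form $R$. Add one spare set to form $\Omega$. Let $Q_x$ run through its branch set and end on entering its own one of the next $p$ sets. The remaining sets form $C'$. The ports are the vertices of $X$, and Lemma 2.3 gives (4).

In the flat case, put $d=d(p)$ and $\rho_1=\rho+p$. Choose $p$ ports for box $\rho_1$. We claim that $X$ is linked to them in $H$ using only this box and the port edges. A set $\Sigma$ of fewer than $p$ vertices misses one of the rings $\rho+1,\dots,\rho_1$. It also misses a column joining all these rings to a port. By independence, a path avoiding $\Sigma$ joins $X$ to that ring, and this path stays in the box until it first meets the ring. Menger's theorem proves the claim.

Extend the linking paths along their columns until they enter ring $\rho_1+d+1$. Let $\Omega$ be the part of $V(H)$ in box $\rho_1+d$. Let $C'$ begin at ring $\rho_1+d+2$, and let $R$ be as in the definition of a reflecting grid. The continuing columns prove (1). Statements (2)–(4) follow from the construction. ∎

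## 6. Neighbourhoods with robust exits

Fix $C\subseteq H$ and a set $\Delta\supseteq A$ disjoint from the members of $C$. Throughout this section, $\theta$ is large compared with all other constants.

An *open set* is a set $U$ of cells of $H$ that contains every edge incident with one of its vertices. We also require that it contain no vertex of $\Delta$. Let $\bar U$ be its closure, and put
$$\partial U=\bar U\setminus U,\qquad\kappa(U)=|\partial U\setminus\Delta|.$$
The function $\kappa$ is submodular. Connectedness of $U$ is meant topologically. Passing to a component can only shrink the boundary. The *star* of a vertex consists of the vertex and its edges.

Call $U$ *small* if $\bar U$ misses a member. By (C1), if $U$ is small and $\kappa(U)<\theta$, then $\bar U$ meets at most $\kappa(U)$ members. So a union of boundedly many small sets of bounded $\kappa$ is small.

The next lemma is Marx's important separator argument [Ma].

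**Lemma 6.1.** Let $U$ be connected and open. At most $4^c$ sets are maximal among the connected small open sets $W\supseteq U$ with $\kappa(W)\le c$.

*Proof.* Consider more generally the family of such $W$ that avoid a given set $J\subseteq\partial U\setminus\Delta$. If it is nonempty, let $\lambda$ be its minimum value of $\kappa$, and let $\hat U$ be a maximal minimizer. Submodularity gives $\kappa(W\cup\hat U)\le\kappa(W)$. So every maximal $W$ contains $\hat U$.

If $\partial\hat U\setminus\Delta=J$, connectedness makes $\hat U$ the only maximal set. Otherwise choose another vertex $v$ of $\partial\hat U\setminus\Delta$. Starting from $\hat U$, either add $v$ to $J$ or add its star to $\hat U$. In both branches $|J|+\lambda$ increases, and it never exceeds $2c$. ∎

**Lemma 6.2.** For all $b,N$ there is $b'$ with the following property. Let $V$ be connected, small and open, with $\kappa(V)\le b$. There are connected small open sets $V\subseteq U\subseteq V'$ and vertex sets $Z',X'$ with $|Z'|+|X'|\le b'$ such that, putting $\Delta'=\Delta\cup Z'$:

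1. $Z'=(\partial U\cap\partial V')\setminus\Delta$.
2. $X'$ consists of $\partial V'\setminus\Delta'$ and some neighbours of $Z'$ outside $\bar V'$. It is independent in $H-\Delta'$, and it spans every vertex of $V'$ in this matroid.
3. For every $S\subseteq X'$ with $|S|\le N$, there are disjoint paths in $H-U-\Delta$ from all vertices of $\partial U\setminus\Delta$ to $X'\setminus S$. Their internal vertices lie in $V'$. The paths from $Z'$ are single edges ending outside $\bar V'$.

*Proof.* Put $c=b(N+1)+N$. Call a vertex outside $\Delta$ *light* if it belongs to a small open set with $\kappa\le c$, and *heavy* otherwise.

*Choice of $U$.* Give light vertices weight $N+1$ and heavy vertices weight $1$. Choose a small open $U\supseteq V$ minimizing the weight of $T=\partial U\setminus\Delta$. We may take $U$ connected. Then $|T|\le b(N+1)$, and:

$(*)$ Let $W\supseteq U$ be small and open, with $\partial W\setminus\Delta\subseteq\Sigma\cup S$, where $S$ consists of at most $N$ heavy vertices outside $T$. Then $|\Sigma|\ge|T|$.

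Indeed, suppose $|\Sigma|<|T|$. Then $\kappa(W)\le c$, so all heavy vertices of $T$ lie in $\partial W$, and hence in $\Sigma$. The weight of $\partial W\setminus\Delta$ is therefore at most that of $T$, minus $N+1$, plus $N$. This contradicts minimality.

*Choice of $V'$.* Take the union of the sets in Lemma 6.1. For each light vertex on its boundary, add a connected small open set containing that vertex with $\kappa\le c$. The result $W_1$ is connected and small, with bounded $\kappa$. It contains every light vertex of $\bar W$ whenever $W\supseteq U$ is connected, small and open with $\kappa(W)\le c$.

Now give heavy vertices of $T$ weight $\lambda=(N+1)|T|$, and all other vertices weight $1$. Choose a connected small open $V'\supseteq W_1$ minimizing the weight of $\partial V'\setminus\Delta$. Its $\kappa$ is bounded. Put $Z'=T\setminus V'$ and $X_0=\partial V'\setminus\Delta'$. The vertices of $Z'$ are heavy. We claim that
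$$r_{\Delta'}(X_0)=|X_0|,\qquad r_{\Delta'}\bigl(X_0\cup N_H(z)\bigr)\ge|X_0|+\lambda\quad(z\in Z').$$

Let $\Sigma$ and a component $Y$ witness one of these ranks. Add to $V'$ the stars of all vertices outside $Y\cup\Sigma\cup\Delta'$. In the second case, also add the star of $z$. The resulting small set has boundary in $\Sigma\cup\Delta'$, with $z$ omitted in the second case. Minimality of $V'$ proves the claim.

We can now greedily enlarge $X_0$ to an independent set $X'$ by adding $N+1$ neighbours for each $z\in Z'$, all distinct. Taking $\Sigma=X_0$ shows that $X_0$ spans the vertices of $V'$. So the added vertices are outside $\bar V'$. This proves (1) and (2), and supplies the paths from $Z'$ in (3).

It remains to link $T\setminus Z'$ to $X_0\setminus S$ in the graph $\bar V'-U-\Delta'-S$. If this fails, Menger's theorem gives a separator $\Sigma_0$ with $|\Sigma_0|<|T\setminus Z'|$. Add to $U$ the stars of all vertices reachable from $T\setminus Z'$ in that graph without meeting $\Sigma_0$. We obtain a connected open set $W\subseteq V'$ with
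$$\partial W\setminus\Delta\subseteq\Sigma_0\cup Z'\cup S.$$
Hence $\kappa(W)\le c$. The vertices of $S\cap\partial W$ lie outside $W_1$, so they are heavy. They also lie outside $T$. This contradicts $(*)$. ∎

## 7. Elimination

**Proposition 7.1.** A graph with a core of sufficiently large order is reducible.

We delete cells one at a time. Each deletion leaves relative classes in which some particles are confined to an open set. We keep exit paths available for those particles, and finally close their classes by reflection.

### States

A *state* $\sigma$ consists of triples $(H_t,U_t,k_t)$ for $1\le t\le s$, and a graph $H=H_{s+1}$. All these graphs are subgraphs of $G$ containing $A$. We require that $U_t$ be open in $H_t$, that $H_{t+1}\subseteq H_t-U_t$, and that $k_t\ge1$. The number of *active particles* is $m=n-\sum k_t\ge0$.

Let $\mathcal K(\sigma)\subseteq D_nG$ be spanned by the tuples that can be divided into groups of sizes $k_1,\dots,k_s,m$ lying in $H_1,\dots,H_s,H$, respectively. Let
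$$\pi_\sigma:\mathcal K(\sigma)\to\mathcal D(\sigma)$$
be the quotient by the subcomplex spanned by tuples with fewer than $k_t$ cells in $U_t$ for some $t$. In a surviving tuple, induction on $t$ shows that group $t$ lies in $U_t$. So $\mathcal D(\sigma)$ has as a basis the tuples of pairwise apart cells with $k_t$ cells in each $U_t$ and $m$ cells in $H$.

Call $\sigma$ *solved* if $\mathsf h(\mathcal D(\sigma))$ is generated by images of cycles of $\mathcal K(\sigma)\otimes_{S_n}M$, each supported on a proper subgraph of $G$. We must solve the state with $s=0$ and $H=G$.

**Lemma 7.2.** Let $V_0\subseteq U^1\subseteq V_1\subseteq\dots\subseteq U^m\subseteq V_m$ be open in $H$. Obtain $\sigma-V_0$ by replacing $H$ with $H-V_0$. Obtain $\tau_k$ by appending $(H,U^k,k)$ and taking $H-V_k$ as the last graph. If $\sigma-V_0$ and all the $\tau_k$ are solved, then so is $\sigma$.

*Proof.* Let $\mathcal D_k\subseteq\mathcal D(\sigma)$ be spanned by the tuples with at most $k$ cells in $V_k$. Then $\mathcal D_m=\mathcal D(\sigma)$ and $\mathcal D_0=\mathcal D(\sigma-V_0)$. There is a degreewise split surjection $\mathcal D_k\to\mathcal D(\tau_k)$ whose kernel lies in $\mathcal D_{k-1}$. Moreover, $\mathcal K(\tau_k)\subseteq\mathcal K(\sigma)$, and $\pi_\sigma$ sends it into $\mathcal D_k$, lifting $\pi_{\tau_k}$.

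Subtracting lifts therefore makes any cycle in $\mathcal D_k\otimes_{S_n}M$ homologous to one in $\mathcal D_{k-1}\otimes_{S_n}M$. Descend to $k=0$. ∎

### Equipment

An *equipment of slack $N$* for $\sigma$ consists of a core $C\subseteq H$, disjoint sets $Z,X\subseteq V(H)\setminus A$, and possibly one further *exceptional* vertex $z_0$. We require:

**(E1)** $X$ is independent in $H-A-Z$. The sets $\bar U_t$ meet $H$ only in $A\cup Z\cup\{z_0\}$.

**(E2)** For every $S\subseteq X$ with $|S|\le N$, there are paths ending in $X\setminus S$ as follows:

- a path $P_{t,v}\subseteq H_t-U_t$ from each $v\in\partial U_t\setminus A$;
- a one-edge path $P_z\subseteq H$ from each $z\in Z$.

Paths with different first vertices are disjoint. Each path avoids $A$, meets $\bigcup\bar U_t$ at most in its first vertex, and has no internal vertex in $H$.

**(E3)** Apart from vertices of $A$, all the sets $\bar U_t$, $Z$, $X$, $\{z_0\}$ and all these paths lie inside $C$.

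Put $N_0=0$. For $m\ge1$, apply Lemma 6.2 successively $m$ times, starting with $b=2$ and always using $N=N_{m-1}$. Let $b_m$ bound all the resulting constants $b'$, and put $N_m=N_{m-1}+b_m$.

**Claim.** There are constants $\theta_m$ such that a state with $m$ active particles is solved if it has an equipment with slack $N_m$, no exceptional vertex, a core of order at least $\theta_m$, and $|X|\le b_{m+1}+\dots+b_n$.

For $m=n$ and $X=Z=\varnothing$, this is Proposition 7.1. We prove the claim by induction on $m$. Choose $\theta'$ large enough for the applications of Lemma 6.2, much larger than $\sum b_j$, and larger than $b_m+\theta_j$ for all $j<m$. Choose $\theta_m\ge\theta'$ by Lemma 5.1 with $p=\sum b_j$.

**Step 1: a single deletion.** A *seed* is an edge, an isolated vertex, or a leaf together with its edge. We require that it contain no vertex of $A\cup Z$. We also require that its closure meet $\operatorname{In}(C)$ and contain the exceptional vertex, if there is one.

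Suppose $\sigma$ has slack $N_m$, the stated bound on $|X|$, and a core of order at least $\theta'$. We show that, for a seed $V_0$, the state $\sigma$ is solved if $\sigma-V_0$ is.

Put $\Delta=A\cup Z$. Obtain $U^k\subseteq V_k$ from $V_{k-1}$ by Lemma 6.2. By Lemma 7.2 and induction, it suffices to equip each $\tau_k$. Fix $k$, and write $U,V',Z',X'$ for the data given by Lemma 6.2.

Deleting $Z'$ lowers the rank of $X$ by at most $|Z'|$. So we can extend $X'$ to an independent set $X^+=X'\sqcup X''$ in $H-\Delta'$, where
$$X''\subseteq X,\qquad|X\setminus X''|\le|X'|+|Z'|\le b_m.$$
By Lemma 6.2(2), $X''$ avoids $\bar V'$. Put $Z^+=Z\cup Z'$.

Apply (C2) to $\bar V'-A$ together with the edges from $Z'$ to $X'$. This discards at most $b_m$ members and gives a core in $H-V'$. The set $X^+$ remains independent in $H-V'-\Delta'$, because a path from the new core that avoids $\Delta'$ meets $X'$ before it can enter $V'$.

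If $z_0$ exists, then $z_0\in\bar U\setminus\Delta\subseteq V'\cup Z'$. So no exceptional vertex is needed, and (E1) holds.

For (E2), let $S\subseteq X^+$ have size at most $N_{m-1}$. Take:

- the old paths avoiding $(S\cap X'')\cup(X\setminus X'')$, a set of size at most $N_m$;
- the new paths from Lemma 6.2(3), avoiding $S\cap X'$;
- for $v\in\partial U\cap Z$, the old edge $P_v$ as $P_{s+1,v}$.

An old path meets $H$ only at its end in $X''$, and possibly at its first vertex in $Z\cup\{z_0\}$. The new paths avoid $X''\cup Z$, and can contain $z_0$ only as a first vertex. This gives all the required disjointness. The edges $P_z$ for $z\in Z^+$ survive in $H-V'$, since they end outside $\bar V'$. Thus (E2) holds, and the choice of core gives (E3). By induction, $\tau_k$ is solved.

**Step 2: removing $Z$.** Remove one vertex from $Z$ and declare it exceptional. Delete its edges one at a time, and then delete the vertex. Each deletion removes a seed and preserves the equipment. Repeating this, and using Step 1, we reduce to the case $Z=\varnothing$ with no exceptional vertex.

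**Step 3: clearing space.** Apply Lemma 5.1 and use $C'$ as the core. Delete the following seeds in order:

- the edges meeting $\Omega$ that lie on no $Q_x$;
- the resulting isolated vertices of $\Omega$;
- the first remaining vertex of a path $Q_x$ together with its edge, repeatedly, until only the last vertices remain.

At each deletion of the third kind, replace the deleted vertex of $X$ by its successor, and lengthen the paths in (E2).

The current set $X$ stays independent. Suppose a set $\Sigma$ with $|\Sigma|<|X|$ separated it from a member of $C'$. Replace $\Sigma\cap\Omega$ by the last vertices of the paths $Q_x$ that it meets. The resulting set would contradict Lemma 5.1(1). The remaining conditions are preserved, with Lemma 5.1(2) giving (E3).

By Step 1, it remains to solve the state $\sigma'$ whose last graph is $H-\Omega$.

**Step 4: reflection.** Take the paths of (E2) as they were at the start of Step 3, with $S=\varnothing$. Extend them along the $Q_x$ to the ports. Let $\Gamma$ consist of these paths, the segments of all the $Q_x$ up to their ports, the sets $\bar U_t$, and $A$. Lemma 5.1(4) gives $\Gamma\rightsquigarrow R$, say by $\sum\mu_\varphi\varphi$.

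For a cell $c\in U_t$ with $\partial c=\sum_v\varepsilon_vv$, put
$$\hat c=c+\sum_{v\in\partial U_t\setminus A}\varepsilon_vP_{t,v},\qquad\lambda_\varphi(c)=\hat c-\varphi(\hat c).$$
The boundary of $\hat c$ is the relative boundary of $c$ plus a combination of ports and vertices of $A$. These are fixed by $\varphi$. So $\lambda_\varphi$ is a chain map on $C_*(\bar U_t,\partial U_t)$. Let $\lambda_\varphi$ be the identity on $C_*(H-\Omega)$, and define the equivariant chain map
$$\Lambda=\sum\mu_\varphi\,\lambda_\varphi^{\otimes n}:\mathcal D(\sigma')\to C_*(G)^{\otimes n}.$$

We check that $\Lambda$ takes values in $D_nG$. For a basis tuple, (E2) shows that the chains $\hat c_i$ and the active cells are pairwise apart. Expand the tensor product, and fix the set $J$ of factors to which $\varphi$ is applied. Let $Z_0$ be the set of roots touched by the other factors. Those factors meet $R$ only in $Z_0$. The factors indexed by $J$ form an element of $D_{|J|}(\Gamma-Z_0)$, and the signed sum sends it into $D_{|J|}(R-Z_0)$. So no collisions remain.

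Finally, $\lambda_\varphi(c)-c$ lies in $H_t-U_t$ for $c\in U_t$. Therefore $\Lambda$ takes values in $\mathcal K(\sigma')$, and $\pi_{\sigma'}\Lambda$ is the identity. The image of $\Lambda$ avoids the spare vertex of Lemma 5.1(3). So $\sigma'$ is solved. This proves the claim and Proposition 7.1. ∎

## 8. Proof of Theorem 2.1

By Proposition 7.1, irreducible graphs exclude some fixed clique minor $K_t$. Let $a$ be given by (R4), and put $k=a+2$. We first show that there is an increasing function $f$ such that, in an irreducible graph:

$(**)$ Every $k$-piece with at least $f(q)$ edges properly contains a $k$-piece with more than $q$ edges.

Let $P$ be a $k$-piece. Suppose its treewidth is at least a sufficiently large number $w(q)$. Apply (R4) to $P$, and pass to a subsquare whose blocks avoid $\partial P$. This is a large flat grid of $G$. By Lemma 4.1 and Proposition 7.1, it has a pocket with more than $q$ vertices. The edges incident with that pocket form the required piece.

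Otherwise $P$ has a branch decomposition of width at most $w(q)$. Root it and repeatedly follow the larger child. This gives a chain of $(w(q)+k)$-pieces from a single edge up to $P$, each at most twice as large as its predecessor. Proposition 3.1 then bounds $|P|$. This proves $(**)$.

Now start with $E(G)$ and repeatedly pass to a largest properly contained $k$-piece. Read backwards, the resulting chain satisfies $P_1=\varnothing$ and $|P_{j+1}|<f(|P_j|)$. Proposition 3.1 bounds its length, and hence bounds $|E(G)|$.

An irreducible graph also has at most $n$ isolated vertices, since $D_nG$ splits according to which isolated vertices are occupied. This proves Theorem 2.1 and Theorem A. ∎

## 9. Regularity

The argument here is modelled on that of Conca and Herzog for products of linear ideals [CH].

*Proof of Theorem B.* By localization and faithfully flat extension, we may assume that the coefficient ring $\Bbbk$ is local with infinite residue field.

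We prove a more general statement. Let $f_v:L_v\to W$ be a finite family of maps between finite free $\Bbbk$-modules. Assume that, for every set $T$ of indices, $W_T=\sum_{v\in T}f_v(L_v)$ is a direct summand of $W$. Put $R=\operatorname{Sym}W$ and
$$C=\bigotimes_v\bigl(R(-1)\otimes L_v\to R\bigr),$$
where the factors lie in homological degrees $1,0$ and the tensor product is over $R$. We claim that $\operatorname{reg}H_q(C)\le2q$.

The reduced Świątkowski complex, which computes $\mathcal H_*(G)$ [ADK], has this form. There $W=\Bbbk^{E(G)}$, and $L_v$ is spanned by differences of half-edges at $v$. Each $W/W_T$ is free on a set of equivalence classes of edges, so the hypothesis holds.

In this proof, *torsion* means $R_+$-power torsion. We use two standard facts [BS]. A finitely generated graded module $N$ is generated in degrees at most $\operatorname{reg}N$. If $y$ is a linear form and $(0:_Ny)$ is torsion, then $\operatorname{reg}N$ is the maximum of $\operatorname{reg}(N/yN)$ and the top degree of the torsion of $N$.

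Induct on the rank of $W$, and then on $q$. If $W=0$, then $H_q=H_q(C)$ lies in degree $q$. Otherwise choose $y\in W$ generic modulo the maximal ideal of $\Bbbk$. Then $W/\Bbbk y$ is free, the induced family satisfies the same hypothesis, and $y$ has torsion kernel on $H_q$ and $H_{q-1}$. Consider
$$0\to H_q/yH_q\to H_q(C/yC)\to(0:_{H_{q-1}}y)(-1)\to0.$$
By induction, the middle term has regularity at most $2q$. The last term is torsion and lies in degrees at most $2q-1$. Hence $\operatorname{reg}(H_q/yH_q)\le2q$.

It remains to show that a torsion element $\xi\in H_q$ of degree greater than $2q$ vanishes. If $\sum_vf_v(L_v)\ne W$, then $C$ is obtained by adjoining a polynomial variable, so $H_q$ has no torsion. Assume therefore that this sum is $W$.

The image of $\xi$ in $H_q/yH_q$ vanishes. So $\xi=y\eta$, where $\eta$ is torsion of degree at least $2q$. Let $C^v$ be the complex with the factor $v$ omitted. There is an exact sequence
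$$H_q(C^v)\to H_q(C)\to L_v\otimes H_{q-1}(C^v)(-1).$$
By induction, the last term has no torsion in degrees at least $2q$. Thus $\eta$ is represented by a cycle $z$ of $C^v$. For $l\in L_v$ we have $f_v(l)z=\partial(l\otimes z)$, so $f_v(L_v)$ annihilates $\eta$. This holds for every $v$, and therefore $\xi=y\eta=0$. ∎

*Proof of Corollary C.* Part (1) follows from Theorem B and Theorem A for $n\le2q$.

For (2), an integral class killed by $r$ is the Bockstein of a class with coefficients in $\mathbb Z/r$. Apply Theorem A with $M=\mathbb Z/r$ or $M=(\mathbb Z/r)[S_n]$. The list $\mathcal G_n$ does not depend on $r$. So, for fixed $n$, all torsion is generated by images of torsion classes on finitely many graphs, and its exponent is bounded. In the unordered case, the Bockstein is $\mathbb Z[E(G)]$-linear. Theorem B for $\mathcal H_{q+1}(G;\mathbb Z/r)$ then reduces the bound to $n\le2q+2$. Isolated vertices only contribute direct sums of these groups.

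For (3), the module is generated by its parts with at most $2q$ particles. Each such part is a finitely generated FI-module by [RW, Theorem G]. ∎

## 10. Torsion in ordered configuration spaces

The following retract is suggested by the configuration spaces with sinks of [CL].

*Proof of Theorem D.* Let $\Theta$ have two vertices $a,b$ joined by five edges, with midpoints $c_1,\dots,c_5$. Gluing five copies of $\Theta$ along these midpoints gives $K_{5,10}$. Let
$$Y=\{x\in\Theta^5:\text{no two coordinates equal the same }c_j\}.$$
Placing particle $i$ in copy $i$ defines a map $Y\to F_5(K_{5,10})$. Folding the copies together defines a left inverse. So $Y$ is a retract of $F_5(K_{5,10})$.

Call a cube of $\Theta^5$ *bad* if two of its coordinates use the same open edge. The centre of a bad cube is not in $Y$, and radial projection from the centre preserves $Y$. Treating bad cubes in decreasing dimension gives a deformation retraction of $Y$ onto the union of the remaining cubes.

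Now split
$$C_*(\Theta)=\mathbb Za\oplus\bigl(\mathbb Z^5\to\mathbb Z(b-a)\bigr).$$
The chain complex of that union has a direct summand in which all five factors come from the second term. Its basis consists of the partial injections from five particles to five edges. Its differential removes one assignment at a time, with the usual signs. This is the augmented chain complex of the $5\times5$ chessboard complex, shifted up by one. The second homology of that chessboard complex is $\mathbb Z/3$ [SW]. ∎
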